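\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{definition}
\numberwithin{equation}{section}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Rem}[equation]{Remark}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\ax}{\mathbf{a}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\rot}{\mathrm{rot}}
\DeclareMathOperator{\Div}{Div}
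\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\title{Uniqueness of blowups, critical forcing and torque}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Colding and Minicozzi proved that mean curvature flow has a unique blowup at a multiplicity one cylindrical singularity. We extend this to Brakke flows of any codimension, to every multiplicity less than two, and to forcing terms that are merely square integrable in the scale-invariant sense, provided that their torque is integrable. This covers volume preserving mean curvature flow. The proof gives a law of motion for the axis. Without forcing, it bounds the total rotation linearly by the drop in Gaussian area. Examples show that the multiplicity bound and both integrability exponents are sharp. We also construct an unforced Brakke flow, with real multiplicities close to one, whose tangent flows at one point are a triple cylinder and a continuum of other shrinkers.
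\end{abstract}

\maketitle

\section{Introduction}

We determine what can turn the axis of a cylindrical singularity. For mean curvature flow (MCF) of hypersurfaces, Colding and Minicozzi \cite{CM1} showed that the axis converges, so that the blowup is unique. Here the flow may be driven by any forcing term that gives a finite error in Huisken's monotonicity formula \cite{H}. We show that the axis then travels a finite distance exactly when the part of the torque that acts on it is integrable.

At this level of integrability the flow need not be a graph over any part of the cylinder. In dimension three or more, for instance, the forcing can hold a dense family of tiny spheres in place. The proof therefore uses no parabolic regularity theory. It does not use a gradient Lojasiewicz inequality either.

\subsection{Forced flows and their tangent flows}

Fix $1\le k\le n<N$. By a \emph{surface} we mean a Radon measure $\mu=\vartheta\,\cH^n\llcorner M$ on $\RR^N$, with $M$ countably $n$-rectifiable and $\vartheta\ge1$, that has generalized mean curvature $\bH\in L^2_{loc}(\mu)$. The multiplicity $\vartheta$ need not be an integer. Submanifolds are identified with their area measures.

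A family of Radon measures $M_t$, $-1\le t<0$, is a \emph{Brakke flow with forcing $G$} (cf.\ \cite{B}, \cite{KT}) if the following hold.
\begin{itemize}
\item For almost every $t$, $M_t$ is a surface and $\bH$ and $G$ are normal to it.\footnote{For integer multiplicity, $\bH$ is automatically normal by \cite{B}.} Both fields are in $L^2_{loc}(dM_t\,dt)$.
\item For all $t_1<t_2$ and $0\le\psi\in C^1_c(\RR^N\times[t_1,t_2])$,
\begin{equation}\label{e:brakke}
\int\psi\,dM_t\,\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\big(\partial_t\psi+\langle\nabla\psi-\psi\,\bH,\bH+G\rangle\big)\,dM_t\,dt\,.
\end{equation}
\item There is a $\Lambda$ with $M_t(B_r)\le\Lambda r^n$ for all $r\ge\sqrt{-t}$, where $B_r=B_r(0)$.
\end{itemize}

We blow up at the origin in space-time. Put $s=-\log(-t)$, let $\mu_s$ be the dilation $M_t/\sqrt{-t}$, and set $g(x,s)=\sqrt{-t}\,G(\sqrt{-t}\,x,t)$. Gaussian integrals are written
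\[
[f]=[f]_\mu=\int f\,\e^{-\frac{|x|^2}{4}}\,d\mu\,,\qquad \|f\|^2=[\,|f|^2]\,,\qquad F(\mu)=[1]\,.
\]
The error term in the monotonicity formula is finite when
\begin{equation}\label{e:L2}
\int_0^\infty\|g\|^2\,ds=\int_{-1}^0\!\int|G|^2\,(-t)^{-\frac n2}\,\e^{\frac{|x|^2}{4t}}\,dM_t\,dt<\infty\,.
\end{equation}
This condition is scale invariant. When it holds, the tangent flows (for $t<0$) are the self-similar flows generated by the limit points of $\mu_s$ as $s\to\infty$. The \emph{torque} $\cT(s)\in\so(N)$ is defined by
\[
\langle\cT(s),J\rangle=[\langle g,Jx\rangle]_{\mu_s}\quad\text{for all }J\in\so(N)\,.
\]
Let $\cC_k$ be the manifold of all rotations of the cylinder $\Sph^k_{\sqrt{2k}}\times\RR^{n-k}$ in $\RR^N$.

\begin{Thm}\label{t:main}
Let $M_t$ be a Brakke flow with forcing that satisfies \eqref{e:L2}. Suppose that one tangent flow at the origin is a cylinder in $\cC_k$ with multiplicity $\theta<2$. Then every tangent flow there is a cylinder in $\cC_k$ with multiplicity $\theta$. If in addition
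\begin{equation}\label{e:L1}
\int_0^\infty|\cT|\,ds<\infty\,,
\end{equation}
then the tangent flow is unique.
\end{Thm}

\begin{Cor}\label{c:main}
A cylindrical tangent flow of multiplicity less than two is unique in each of the following cases.
\begin{enumerate}
\item $\|g\|\in L^1\cap L^2(0,\infty)$. This holds if $\|G\|_{L^p(M_t)}\in L^q(-1,0)$ with $p,q\ge2$ and $\frac np+\frac2q<1$.
\item $N=n+1$ and the forcing is a pressure $\lambda\in L^2(-1,0)$. That is, $|G|\le|\lambda(t)|$ and $G\,dM_t=-\lambda(t)\,D\chi_{E_t}$ for sets $E_t$ of locally finite perimeter.
\item $M_t$ is a smooth volume preserving MCF of closed embedded hypersurfaces, and $0$ is its first singular time.
\end{enumerate}
\end{Cor}

The main theorem of \cite{CM1} is the case $G=0$, $\theta=1$, $N=n+1$ of Theorem \ref{t:main}; there the first assertion is due to Colding, Ilmanen and Minicozzi \cite{CIM}. Higher codimension was treated in \cite{CM2}. Other proofs were given by Zhu \cite{Z}, Ghosh \cite{G1} and Bamler--Lai \cite{BL}, and there are free boundary versions \cite{BH}, \cite{G2}. Without forcing, uniqueness is also known for multiplicity one compact \cite{Sc} and asymptotically conical \cite{CS} shrinkers. The preprint \cite{O} treats all first singularities of closed embedded surfaces in $\RR^3$.

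The closest earlier result is that of Hirsch and Zhu \cite{HZ}. Working locally in space, they allow forcing by a smooth ambient vector field. Then $g$ decays exponentially, and they can use Brakke regularity and higher order curvature estimates. In case (1) above, $G$ need not be continuous or bounded, and the range of $p,q$ is the whole subcritical range of \cite{KT}. Case (2) is critical, and $\|g\|$ need not be integrable there.

\subsection{The motion of the axis}

Theorem \ref{t:main} comes from an estimate that is uniform in the length of the time interval. Let $\cM$ be the space of Radon measures with $\mu(B_r)\le\Lambda r^n$ for all $r\ge1$, with the topology of weak convergence. Set
\[
\sigma(a,b)=F(\mu_a)-F(\mu_b)+\int_a^b\|g\|^2\,ds\,.
\]
We will see that $\sigma\ge0$. We write $\Var$ for the total variation of a path in $\cC_k$.

\begin{Thm}\label{t:axis}
Given $N$, $\Lambda$ and $\theta\in[1,2)$, there are a constant $C$, a neighborhood $\cU\subset\cM$ of $\theta\,\cC_k$, and a continuous $O(N)$-equivariant map $\ax:\cU\to\cC_k$ with $\ax(\theta\Sigma)=\Sigma$ for all $\Sigma\in\cC_k$, such that the following holds. If a rescaled Brakke flow with forcing lies in $\cU$ for $s\in[a,b]$ and $\sigma(a,b)<\infty$, then
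\begin{equation}\label{e:axis}
C^{-1}\int_a^b|\cT'|\,ds-C\,\sigma(a,b)\le\Var_{[a,b]}\ax(\mu_s)\le C\int_a^b|\cT'|\,ds+C\,\sigma(a,b)\,.
\end{equation}
Here $\cT'(s)$ is the part of $\cT(s)$ orthogonal to the infinitesimal symmetries of $\ax(\mu_s)$.
\end{Thm}

For ordinary MCF this reads
\[
\Var_{[a,b]}\ax(\mu_s)\le C\,\big(F(\mu_a)-F(\mu_b)\big)\,.
\]
The Lojasiewicz method controls the motion of the whole surface, but only by a fractional power of differences of $F$; see \cite{CM3}. The first power of $\sigma$ in \eqref{e:axis} is optimal by Remark \ref{r:power}.

\subsection{Non-uniqueness}

Each hypothesis of Theorem \ref{t:main} is sharp. The most natural further improvement would be to allow all multiplicities, at least when $G=0$. This is false as well.

\begin{Thm}\label{t:examples}
For $1\le k<n$ and $N=n+1$, there are flows with forcing that have more than one tangent flow at the origin and have any one of the following properties.
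\begin{enumerate}
\item A tangent flow is a multiplicity one cylinder in $\cC_k$, \eqref{e:L2} holds, and $|\cT|\in L^p$ for all $p>1$.
\item A tangent flow is a multiplicity one cylinder in $\cC_k$, $\cT\equiv0$, and $\|g\|\in L^p$ for all $p>2$.
\item A tangent flow is a multiplicity two cylinder in $\cC_k$, \eqref{e:L2} holds, and $\cT\equiv0$.
\end{enumerate}
Moreover, for each $n\ge1$ and $\epsilon>0$:
\begin{enumerate}
\item[(4)] There is a Brakke flow in $\RR^{n+2}$ with $G=0$ and multiplicities in $[1,1+\epsilon]$ that has a continuum of tangent flows at the origin. One of them is $\Sph^1\times\RR^{n-1}$ with multiplicity three.
\end{enumerate}
\end{Thm}

Compare (4) with Kol\'a\v r's stationary varifolds with non-unique tangents \cite{K}, which have no lower density bound. The flow in (4) is not integral, although its tangent flows are. We do not settle whether cylinders of higher multiplicity are unique for unforced \emph{integral} flows. By (4), a proof covering all codimensions would have to use integrality for more than a lower density bound.

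\subsection{Symmetry in place of a Lojasiewicz inequality}

Let $\phi=\bH+\frac12x^\perp$, which is minus the gradient of $F$. The distance from a surface to $\cC_k$ is bounded only by $\|\phi\|^{1/2}$, because the cylinder has non-integrable Jacobi fields. However, these fields are invariant under rotations of $\Sph^k$. We show that the distance to a \emph{surface of revolution} is bounded by $\|\phi\|$ itself (Theorem \ref{t:static}).

The velocity of the flow is $\phi+g$, and $\phi$ is orthogonal to every rotation field. As a result, the speed of the axis is given by the torque, up to an error of the size of the velocity times the asymmetry. This error is quadratic in $\phi$ and $g$, so the monotonicity formula integrates it.

Several ingredients have earlier sources. That necks become rotationally symmetric faster than they become cylindrical is central to \cite{GKS} and \cite{BC}. Orthogonality conditions are used to select parameters in \cite{GKS}. Comparison with approximate solutions built from Jacobi fields follows \cite{Sz} and \cite{G1}. The second order obstruction goes back to \cite{CIM}, \cite{CM2} and \cite{Z}. Our varifold estimates combine Allard's tilt and blowup arguments \cite{A} with a Gaussian inequality of Ecker \cite{E}.

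\section{Monotonicity for forced flows}

This section reduces Brakke's inequality to the one consequence that we need.

Constants $C$ depend only on $N$, $\Lambda$ and $\theta$, unless a test function or a particular flow has been fixed. The letter $P$ denotes a function $C(1+|x|)^C$, so $[P]\le C$ on $\cM$. Both may change from one use to the next. The space $\cM$ is compact, and $\mu\mapsto[f]_\mu$ is continuous when $f$ is continuous and $|f|\le P$. We give $\cM$ the rotation invariant metric
\[
\dist(\mu,\mu')=\sup\big\{[\psi]_\mu-[\psi]_{\mu'}:\ |\psi|+|\nabla\psi|\le1\big\}\,.
\]

Given a surface, let $\Pi$ be the projection onto its tangent plane, let $\nabla^T=\Pi\nabla$, and put
\[
\Div X=\Tr(\Pi\,DX)-\tfrac12\langle x,X\rangle\,.
\]
If $\mu\in\cM$ is a surface with $\|\phi\|<\infty$, then the definition of $\bH$ and a cutoff argument give
\begin{equation}\label{e:FV}
[\Div X]=-[\langle\phi,X\rangle]\quad\text{for all $C^1$ fields with }|X|+|DX|\le P\,.
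\end{equation}
Since $\Div Jx=0$ for $J\in\so(N)$, the normal field $V=\phi+g$ satisfies
\begin{equation}\label{e:torque}
[\langle V,Jx\rangle]=\langle\cT,J\rangle\,.
\end{equation}
By the Cauchy--Schwarz inequality, $|\cT|\le C\|g\|$.

\begin{Lem}\label{l:mono}
Suppose that $\int_a^b\|g\|^2<\infty$ and write $\sigma=\sigma(a,b)$. Then
\begin{equation}\label{e:energy}
\int_a^b\big(\|\phi\|^2+\|g\|^2\big)\,ds\le2\sigma\,.
\end{equation}
For each bounded $C^1$ function $\psi$ with $|\nabla\psi|\le P$,
\begin{equation}\label{e:move}
\Big|\,[\psi]_{\mu_b}-[\psi]_{\mu_a}-\int_a^b[\langle\nabla\psi,V\rangle]\,ds\,\Big|\le\sigma\,\sup|\psi|\,.
\end{equation}
In particular,
\begin{equation}\label{e:slow}
\dist(\mu_a,\mu_b)\le C\big(\sqrt{(b-a)\,\sigma}+\sigma\big)\,.
\end{equation}
\end{Lem}

\begin{proof}
For $0\le\chi\in C^1_c(\RR^N)$, rescaling \eqref{e:brakke} bounds the change of $\int\chi\,d\mu_s$ from above by the time integral of
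\[
\int\Big(\frac n2\chi+\frac12\langle x,\nabla\chi\rangle+\langle\nabla\chi-\chi\bH,\bH+g\rangle\Big)d\mu_s=\int\langle\nabla\chi-\chi\bH,V\rangle\,d\mu_s\,.
\]
The equality is the first variation formula for $\chi x/2$. Taking $\chi=\psi\,\e^{-|x|^2/4}$, we get
\begin{equation}\label{e:rbrakke}
[\psi]_{\mu_b}-[\psi]_{\mu_a}\le\int_a^b[\langle\nabla\psi-\psi\,\phi,V\rangle]\,ds
\end{equation}
for $0\le\psi\in C^1_c$. When $\psi=\zeta^2$, the integrand is at most $-\frac12\zeta^2|\phi|^2+C(|\nabla\zeta|^2+\zeta^2|g|^2)$. Letting $\zeta\uparrow1$ shows that $\int_a^b\|\phi\|^2<\infty$. By dominated convergence, \eqref{e:rbrakke} then holds for all bounded $\psi\ge0$ with $|\nabla\psi|\le P$.

The choice $\psi=1$ gives \eqref{e:energy}, since $\langle\phi,V\rangle\ge\frac12(|\phi|^2-|g|^2)$. If $|\psi|\le1$, apply \eqref{e:rbrakke} to $1\pm\psi$ and use $-\langle\phi,V\rangle\le\frac14|g|^2$. This gives \eqref{e:move}. Together, the two estimates imply \eqref{e:slow}.
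\end{proof}

\section{Distance to surfaces of revolution}

We now consider a single surface that is weakly close to a cylinder. The goal is Theorem \ref{t:static}, which bounds its distance to a surface of revolution linearly by $\|\phi\|$. All surfaces in this section lie in $\cM$ and have $\|\phi\|<\infty$.

\subsection{The model surfaces}

Write $x=(z,y,w)\in\RR^{k+1}\times\RR^{n-k}\times\RR^{N-n-1}$ and $\nu=z/|z|$. From now on, $\Sigma=\{|z|=\sqrt{2k},\ w=0\}$. Let $\cS$ be the space of symmetric matrices on $\RR^{n-k}$. All matrix norms are Hilbert--Schmidt. For $Q\in\cS$ put
\[
p_Q=\langle Qy,y\rangle-2\Tr Q\,,\qquad u_Q=\frac{p_Q}{1+|Q|^2|y|^6}\,,\qquad\Sigma_Q=\{|z|=\sqrt{2k}+u_Q(y),\ w=0\}\,.
\]
Let $d$ be the distance to $\Sigma_Q$, let $\pi$ be the nearest point projection, and set $\xi=x-\pi(x)$. Let $\bN$ be the projection onto the normal space of $\Sigma_Q$ at $\pi(x)$. The \emph{tilt} of a surface relative to $\Sigma_Q$ is
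\[
e=|\bN\,\Pi|=\tfrac1{\sqrt2}\,|\Pi^\perp-\bN|\,.
\]
Finally, $\Pi_y$ is the projection onto $\RR^{n-k}$. The next lemma is proved in Appendix \ref{s:app}.

\begin{Lem}\label{l:model}
If $|Q|$ is small, then the following hold on $\{d<1\}$.
\begin{enumerate}
\item $|z|>\frac13$, and $\xi$ is smooth in $(x,Q)$ with each partial derivative bounded by some $P$. Moreover, $\xi=(\alpha z,\beta,w)$, where $\alpha$ and $\beta$ depend only on $(|z|,y,Q)$.
\item $D\xi$ is symmetric and $D\xi=\bN+O(d)$.
\item $\Div\xi\ge e^2-C(de+d^2)-|Q|^2Pd$.
\item $|\bN\,\Pi_y|=2|Qy|+O(|Q|^2P)$.
\end{enumerate}
\end{Lem}

We truncate $d$ at a height comparable to $1/|x|$. This makes the test functions below bounded, as \eqref{e:move} requires. Let $\omega=(1+\kappa^2|x|^2)^{1/2}$, where $\kappa\in(0,1]$ will be fixed in Lemma \ref{l:weight}. Choose a smooth $\eta_0:[0,\infty)\to[0,1]$ that is $1$ on $[0,\frac12]$ and $0$ on $[\frac34,\infty)$. Define
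\[
\eta=\eta_0(\omega d)\,,\qquad h=\int_0^{\omega d}\eta_0\,,\qquad E(\mu,Q)^2=\big[(1+|x|^2)(h^2+e^2)\big]\,,
\]
where we set $e=0$ on $\{\omega d\ge1\}$. Thus $h=\omega d$ on $\{\omega d\le\frac12\}$ and $\frac12\le h\le1$ elsewhere. In particular, $E\le C$, and $\omega d\le2h$ on the support of $\eta$. The functions $\eta$, $h^2$ and $\eta\xi$ are smooth on $\RR^N$. From $|\Pi\xi|\le ed$, $|\nabla\omega|\le1$ and Lemma \ref{l:model}(2), we get
\begin{equation}\label{e:basic}
|\nabla\eta|\le C\omega\,,\qquad|\nabla^Th^2|\le Ch\,(\omega e+h)\,,\qquad|\nabla^T(\eta\xi)|\le C(e+h)\,,
\end{equation}
with $C$ independent of $\kappa$.

The stabilizer of $\Sigma$ is $\mathsf K=O(k+1)\times O(n-k)\times O(N-n-1)$. Let $\fm\subset\so(N)$ be the orthogonal complement of its Lie algebra, and set $\cK=\fm\oplus\cS$. For $v=(J,Q')\in\cK$ define
\[
Y_v=Jx+\omega^{-1}p_{Q'}\,\nu\,,\qquad\Psi_{v,Q}=\eta\,\langle\xi,Y_v\rangle\,.
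\]
Once $\kappa$ is fixed, $|Y_v|\le C|v|\,\omega$ and so $|\Psi_{v,Q}|\le C|v|$. The \emph{moment} $m(\mu,Q)\in\cK$ is given by
\[
\langle m(\mu,Q),v\rangle=[\Psi_{v,Q}]_\mu\,.
\]
It is defined for every $\mu\in\cM$. We write $m^\rot$ for its component in $\fm$.

\begin{Thm}\label{t:static}
Let $1\le\theta<2$. There are $\delta>0$ and $C$ such that every surface $\mu$ with $\dist(\mu,\theta\Sigma)<\delta$ and every $Q$ with $|Q|<\delta$ satisfy
\[
E(\mu,Q)+|Q|^2\le C\big(\|\phi\|+|m(\mu,Q)|\big)\,.
\]
\end{Thm}

\subsection{Ingredients for Theorem \ref{t:static}}

Three lemmas are needed. The first identifies $\cK$ with the space of Jacobi fields; cf.\ \cite{CM1}, \cite{CM2}. Let $\cL=\Delta-\frac12\nabla_{x^T}$ on $\Sigma$. For $v=(J,Q')$, let $Z_v$ be the normal field $(Jx)^\perp+p_{Q'}\,\nu$ on $\Sigma$.

\begin{Lem}\label{l:kernel}
Let $U=u\,\nu+U_w$ be a normal field on $\Sigma$ in Gaussian $L^2$, where $U_w$ is its $w$-component. If $(\cL+1)u=0$ and $(\cL+\frac12)U_w=0$ as distributions, then $U=Z_v$ for some $v\in\cK$. Furthermore, the operator $\bI$ on $\cK$ given by $\langle\bI v',v\rangle=[\langle Z_{v'},Y_v\rangle]_{\theta\Sigma}$ preserves $\fm$ and $\cS$ and is positive definite.
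\end{Lem}

\begin{proof}
Since $\Sigma$ is complete, $\cL$ is essentially self-adjoint on $C_c^\infty$. Hence distributional $L^2$ solutions lie in the corresponding eigenspaces. Products of spherical harmonics and Hermite polynomials form a basis of eigenfunctions of $-\cL$. The eigenvalues on the sphere are $0,\frac12,\frac{k+1}k,\dots$, and those on $\RR^{n-k}$ are $0,\frac12,1,\dots$. Thus $U_w$ is linear in $(z,y)$, and $u$ is the sum of some $p_{Q'}$ and a bilinear function of $z$ and $y$. The map $J\mapsto(Jx)^\perp$ is an isomorphism from $\fm$ onto these linear and bilinear parts.

On $\Sigma$, the function $\langle Jx,\nu\rangle$ is odd in $z$, so the mixed terms of $\bI$ vanish. The remaining terms give $\langle\bI v,v\rangle=[\,|(Jx)^\perp|^2+\omega^{-1}p_{Q'}^2]>0$ for $v\ne0$.
\end{proof}

The second lemma handles the non-compactness of the cylinder. It does not assume that the surface is close to $\Sigma$.

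\begin{Lem}\label{l:weight}
There are $\kappa$, $R_0$ and $C$ such that, for every surface $\mu$ and every small $Q$,
\[
E(\mu,Q)^2\le C\,[h^2\chi_{B_{R_0}}]+C\big(\|\phi\|+|Q|^2\big)^2\,.
\]
\end{Lem}

\begin{proof}
Set $\Phi=\|\phi\|+|Q|^2$ and $\zeta=\omega\eta$. Until $\kappa$ is chosen, no constant depends on it. We have $\zeta d\le2h$ and $d\,|\nabla\zeta|\le C\omega h$. Therefore, by Lemma \ref{l:model}(3),
\begin{align*}
\Div(\zeta^2\xi)&=\zeta^2\Div\xi+2\zeta\langle\nabla\zeta,\Pi\xi\rangle\ge\zeta^2e^2-C\zeta e\,\omega h-Ch^2-|Q|^2Ph\\
&\ge\tfrac12\zeta^2e^2-C\omega^2h^2-|Q|^4P\,.
\end{align*}
Apply \eqref{e:FV}, using $|\zeta^2\xi|\le2\omega h$. Wherever $\zeta\ne\omega$ we have $h\ge\frac12$ and so $e\le Ch$. It follows that
\begin{equation}\label{e:cacc}
[\omega^2e^2]\le C[\omega^2h^2]+C\Phi^2\,.
\end{equation}

Next, $\Div(h^2x)=\langle\nabla^Th^2,x\rangle+(n-\frac12|x|^2)h^2$. Using \eqref{e:FV}, \eqref{e:basic} and $h\le1$, we find
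\[
\tfrac12[\,|x|^2h^2]\le n[h^2]+C\big[\,|x|\,h\,(\omega e+h+|\phi|)\big]\,.
\]
Absorbing and then using \eqref{e:cacc} gives
\[
[\,|x|^2h^2]\le C[h^2]+C\kappa^2[\,|x|^2h^2]+C\Phi^2\,.
\]
Fix $\kappa$ so that $C\kappa^2\le\frac12$. Together with \eqref{e:cacc}, this yields $E^2\le C[h^2]+C\Phi^2$. The part of $[h^2]$ outside $B_{R_0}$ is at most $R_0^{-2}E^2$, which can be absorbed when $R_0$ is large.
\end{proof}

The third lemma is the source of the restriction $\theta<2$. We will use three standard facts about rectifiable varifolds with density at least one.
\begin{itemize}
\item \emph{Compactness} (\cite[5.6]{A}, \cite[42.7]{Si}). A sequence with locally uniformly bounded mass and first variation has a subsequence that converges as varifolds. The limit is rectifiable and has density at least one.
\item \emph{Slicing} (\cite[4.10]{A}). If $\mu$ is a surface and $f$ is smooth, then the total first variation of $\mu\llcorner\{f>t\}$ in $B_R$, integrated over $t\in(t_1,t_2)$, is at most $\int_{B_R}\big((t_2-t_1)|\bH|+|\nabla^Tf|\big)\,d\mu$.
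\item \emph{Sobolev inequality} (\cite[Section 7]{A}, \cite[18.6]{Si}). On a surface, each $0\le f\in C^1_c$ satisfies $\|f\|_{L^{n/(n-1)}(\mu)}\le C\int(|\nabla^Tf|+|\bH|f)\,d\mu$. The exponent is $\infty$ when $n=1$.
\end{itemize}

\begin{Lem}\label{l:compact}
Let $\mu_j\to\theta\Sigma$ be surfaces with $\|\phi_j\|\le1$, where $\theta<2$. Let $U_j$ be smooth vector valued functions with $[\,|U_j|^2+|\nabla^TU_j|^2]_{\mu_j}\le C$. Then there are a subsequence and a function $U$ in Gaussian $L^2(\Sigma)$ such that
\[
[\Xi(x,U_j)]_{\mu_j}\to[\Xi(x,U)]_{\theta\Sigma}
\]
for every continuous $\Xi$ with $|\Xi(x,t)|\le P(x)(1+|t|)$.
\end{Lem}

\begin{proof}
Push $\mu_j$ forward by $x\mapsto(x,U_j(x))$. By the $L^2$ bound, a subsequence converges to a measure $\theta\Sigma\otimes\lambda_x$, where the $\lambda_x$ are probability measures with integrable second moment. The same bound makes $\Xi(x,U_j)$ uniformly integrable. It remains to prove that almost every $\lambda_x$ is a point mass. Treating one component at a time, we may assume that $U_j$ is scalar.

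Fix $R$ and rational numbers $t'<t''$. By slicing, there are $t_j\in(t',t'')$ such that the restrictions of $\mu_j$ to $\{U_j>t_j\}$ and to its complement have uniformly bounded first variation in $B_R$. Along a subsequence they converge there to $a(x)\,\Sigma$ and $(\theta-a(x))\,\Sigma$. By compactness, each of $a$ and $\theta-a$ is almost everywhere either zero or at least one. As $\theta<2$, one of them is zero. Since
\[
a(x)\ge\theta\,\lambda_x\big((t'',\infty)\big)\quad\text{and}\quad\theta-a(x)\ge\theta\,\lambda_x\big((-\infty,t')\big)\,,
\]
almost no $\lambda_x$ charges both half-lines. Varying $t'$, $t''$ and $R$ proves the claim.
\end{proof}

\subsection{The proof of Theorem \ref{t:static}}

Set $\cD f=\Div\nabla f$. Applying \eqref{e:FV} to $\varphi\nabla f-f\nabla\varphi$ gives Green's identity
\begin{equation}\label{e:green}
[f\,\cD\varphi-\varphi\,\cD f]=[\langle\phi,\varphi\nabla f-f\nabla\varphi\rangle]\,.
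\end{equation}
Regarding $Q$ as a matrix on $\RR^N$, we have on every surface
\begin{equation}\label{e:eigen}
\cD w=-\tfrac12w\,,\qquad\cD(|x|^2-2n)=-(|x|^2-2n)\,,\qquad\cD p_Q=-p_Q-2\Tr(Q\,\Pi^\perp)\,.
\end{equation}
Let $\tau=|\Pi^\perp\Pi_y|^2$. Then $|\Tr(Q\,\Pi^\perp)|\le|Q|\,\tau$, and $\Tr(Q\,\Pi^\perp)=\tau$ when $Q$ is the identity $I$ of $\RR^{n-k}$. We claim that
\begin{equation}\label{e:tau}
\big|\tau-4|Qy|^2\big|\le C(e^2+h^2)+|Q|\,P\,(e+h)+|Q|^3P\,.
\end{equation}
On $\{\omega d<1\}$, this follows by squaring $\sqrt\tau=2|Qy|+O(e+|Q|^2P)$, which holds by Lemma \ref{l:model}(4). Elsewhere it is immediate from $h\ge\frac12$.

\begin{proof}[Proof of Theorem \ref{t:static}]
The first three steps prove that, for small $\delta$,
\begin{equation}\label{e:linear}
E\le C\big(\|\phi\|+|m|+|Q|^2\big)\,.
\end{equation}
The last step bounds $|Q|^2$.

\vskip2mm\noindent
{\bf Step 1: Blowing up.} If \eqref{e:linear} fails, then there are $\mu_j\to\theta\Sigma$ and $Q_j\to0$ with $E_j>0$ and
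\begin{equation}\label{e:contra}
\|\phi_j\|+|m_j|+|Q_j|^2=o(E_j)\,.
\end{equation}
For large $j$, Lemma \ref{l:weight} gives
\begin{equation}\label{e:mass}
E_j^2\le C\,[h_j^2\,\chi_{B_{R_0}}]\,.
\end{equation}
The right side tends to zero by weak convergence, so $E_j\to0$. In particular, $\Pi_j-\Pi_\Sigma\to0$ in $L^2_{loc}(\mu_j)$, where $\Pi_\Sigma$ is any continuous extension of the tangent projection of $\Sigma$.

By \eqref{e:basic}, Lemma \ref{l:compact} applies to $U_j=\eta_j\xi_j/E_j$. Since $\bN_jU_j=U_j$, the limit is a normal field $U=u\,\nu+U_w$ on $\Sigma$.

\vskip2mm\noindent
{\bf Step 2: The limit vanishes.} Consider the quadratic polynomial
\[
f_j=|z|^2+|w|^2-2k-2\sqrt{2k}\,p_{Q_j}=(|x|^2-2n)-p_{I+2\sqrt{2k}\,Q_j}\,.
\]
By \eqref{e:eigen} and \eqref{e:tau}, we have $\cD f_j+f_j=O(e_j^2+h_j^2+|Q_j|^2)$ on bounded sets. Also, $f_j=O(|Q_j|^2)$ on bounded subsets of $\Sigma_{Q_j}$. Taylor expansion therefore gives, on bounded sets,
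\[
f_j=2E_j\langle z,U_j\rangle+O(h_j^2+|Q_j|^2)\,,\qquad w=E_j\,(U_j)_w+O(h_j^2)\,.
\]
Let $\varphi\in C_c^\infty(\RR^N)$ be constant in the normal directions near $\Sigma$. From \eqref{e:green} and \eqref{e:contra} we obtain
\[
\big[\langle z,U_j\rangle\,(\cD\varphi+\varphi)\big]_{\mu_j}\to0\,,\qquad\big[(U_j)_w\,(\cD\varphi+\tfrac12\varphi)\big]_{\mu_j}\to0\,.
\]
By Step 1, we may replace $\Pi_j$ by $\Pi_\Sigma$ in $\cD\varphi$. The resulting continuous function equals $\cL\varphi$ on $\Sigma$. Hence $(\cL+1)u=0$ and $(\cL+\frac12)U_w=0$, and Lemma \ref{l:kernel} gives $U=Z_{v'}$ for some $v'$. For every $v\in\cK$,
\[
\langle\bI v',v\rangle=\lim\,[\langle U_j,Y_v\rangle]_{\mu_j}=\lim E_j^{-1}\langle m_j,v\rangle=0\,.
\]
Thus $v'=0$ and $U=0$.

\vskip2mm\noindent
{\bf Step 3: There is no concentration.} Put $k_j=h_j/E_j$. On $\{\omega d_j\le\frac12\}$ we have $k_j=\omega|U_j|$, and elsewhere $k_j\le2h_j^2/E_j$. Since $U=0$, it follows that $k_j\to0$ in $L^1_{loc}(\mu_j)$.

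On the other hand, $k_j^2$ and $|\nabla^Tk_j^2|$ are bounded in $L^1_{loc}(\mu_j)$ by \eqref{e:basic}. Because $h_j\le1$, so is
\[
|\bH_j|\,k_j^2\le\tfrac12|x|\,k_j^2+k_j\,|\phi_j|/E_j\,.
\]
The Sobolev inequality, applied to $k_j^2$ times a cutoff, bounds $k_j$ in $L^p_{loc}(\mu_j)$ for some $p>2$. By interpolation, $k_j\to0$ in $L^2_{loc}(\mu_j)$. This contradicts \eqref{e:mass} and proves \eqref{e:linear}.

\vskip2mm\noindent
{\bf Step 4: The obstruction.} Take $f=|x|^2-2n$ and $\varphi=p_I$ in \eqref{e:green}. By \eqref{e:eigen},
\[
\big|\,[(|x|^2-2n)\,\tau]\,\big|\le C\|\phi\|\,.
\]
Combined with \eqref{e:tau}, this gives
\[
[(|x|^2-2n)\,|Qy|^2]\le C\big(\|\phi\|+E^2+|Q|\,E+|Q|^3\big)\,.
\]
On $\Sigma$ we have $|x|^2-2n=\sum(y_i^2-2)$, and the $y_i$ are independent Gaussians of variance two. So the left side equals $8\,F(\theta\Sigma)\,|Q|^2$ when $\mu=\theta\Sigma$. By continuity, it is at least half of this when $\delta$ is small. Absorbing and using \eqref{e:linear}, we conclude that
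\[
|Q|^2\le C\big(\|\phi\|+E^2\big)\le C\|\phi\|+C\big(\|\phi\|+|m|\big)^2+C|Q|^4\,.
\]
We may assume that $\|\phi\|+|m|\le1$, since $E$ is bounded. Then $|Q|^2\le C(\|\phi\|+|m|)$, and \eqref{e:linear} finishes the proof.
\end{proof}

\section{The axis and its motion}

In this section we construct $\ax$ and prove Theorem \ref{t:axis}. We give $\cC_k=O(N)/\mathsf K$ the invariant metric for which $\dist(\Sigma,\e^J\Sigma)=|J|$ for small $J\in\fm$.

\subsection{Choosing the axis}

For $\mu\in\cM$ and small $(J,Q)\in\cK$, put
\[
\mathsf M_\mu(J,Q)=m(\e^{-J}\mu,Q)\,.
\]
By Lemma \ref{l:model}(1), the derivatives of $\mathsf M_\mu$ up to order two are uniformly bounded and jointly continuous in $(\mu,J,Q)$. For $x\in\Sigma$, the field $\xi(\e^{-J}x)$ vanishes at $(J,Q)=0$, and its derivative there in the direction $v'$ is $-Z_{v'}$. Hence
\[
\mathsf M_{\theta\Sigma}(0)=0\quad\text{and}\quad D\mathsf M_{\theta\Sigma}(0)=-\bI\,.
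\]
Let $2c_0>0$ be the least eigenvalue of $\bI$. On a small fixed ball in $\cK$, and for all $\mu$ near $\theta\Sigma$, we then have
\begin{equation}\label{e:DM}
|D\mathsf M_\mu+\bI|\le c_0\,.
\end{equation}
By the implicit function theorem, $\mathsf M_\mu$ has exactly one zero $(J_\mu,Q_\mu)$ in this ball when $\mu$ is near $\theta\Sigma$. The zero is continuous in $\mu$ and equals $0$ at $\theta\Sigma$. For such $\mu$ and all $S\in O(N)$, we define
\[
\ax(S\mu)=S\,\e^{J_\mu}\,\Sigma\,.
\]

This is consistent once the neighborhood is small enough. Indeed, if $\mu$ and $S\mu$ are both close to $\theta\Sigma$, then $S\e^{J_\mu}=\e^{J'}K$ with $K\in\mathsf K$ and a small $J'\in\fm$. The equation $m(\mu,Q)=0$ is preserved by $(\mu,Q)\mapsto(K\mu,KQK^{-1})$. Thus $(J',KQ_\mu K^{-1})$ is the zero of $\mathsf M_{S\mu}$, and the two definitions agree.

Let $\cU$ be a small invariant open neighborhood of $\theta\,\cC_k$. Each $\mu\in\cU$ can be rotated so that
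\begin{equation}\label{e:normal}
\ax(\mu)=\Sigma\quad\text{and}\quad m(\mu,Q)=0\ \text{ for some }Q\,.
\end{equation}
By shrinking $\cU$, we can make $\dist(\mu,\theta\Sigma)$ and $|Q|$ in \eqref{e:normal} as small as we wish. Theorem \ref{t:static} then says that a surface in $\cU$ is within $C\|\phi\|$ of a surface of revolution about the axis of $\ax(\mu)$.

\subsection{The rotational moments}

The first estimate below ties the change of $m^\rot$ to the torque. The second shows that a change of $Q$ has almost no effect on $m^\rot$.

\begin{Lem}\label{l:rot}
If $\mu\in\cM$ is a surface with $\|\phi\|<\infty$, $Q$ is small, and $J\in\fm$ has $|J|=1$, then
\begin{align}
\big\|(\nabla\Psi_{J,Q}-Jx)^\perp\big\|&\le C\,E(\mu,Q)\,,\label{e:grad}\\
|\partial_Q\,m^\rot(\mu,Q)|&\le C\big(\|\phi\|+E(\mu,Q)\big)\,.\label{e:cross}
\end{align}
\end{Lem}

\begin{proof}
On $\{\omega d<\frac12\}$, Lemma \ref{l:model}(2) gives
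\[
\nabla\Psi_{J,Q}=D\xi\,Jx-J\xi=\bN Jx+O\big((1+|x|)\,d\big)\,,
\]
and $|\Pi^\perp(\bN Jx-Jx)|\le Ce\,|x|$. Elsewhere, $|\nabla\Psi_{J,Q}|+|Jx|\le C\omega\le2C\omega h$. This proves \eqref{e:grad}.

The diagonal blocks of $J$ vanish and $\xi=(\alpha z,\beta,w)$. Hence $\Psi_{J,Q}$, and also its derivative in any unit direction of $\cS$, has the form
\[
\langle z,W_1\rangle+\langle w,W_2\rangle\,.
\]
Here $W_1$ and $W_2$ are smooth functions of $(|z|,y,w)$ that are supported in $\{\omega d\le\frac34\}$. They and their gradients are bounded by $P$. Since $|w|\le d\le2h$ on the support, $|[\langle w,W_2\rangle]|\le CE$.

For the other term, use the field $X=|z|^2W_1-\langle z,W_1\rangle z$. It takes values in the orthogonal complement $z^\perp$ of $z$ in $\RR^{k+1}$, so $\langle x,X\rangle=0$. The tangent plane of $\Sigma_Q$ at $\pi(x)$ is the sum of $z^\perp$ and a subspace of $\RR z\oplus\RR^{n-k}$. Derivatives of $X$ along the second summand stay in $z^\perp$, so they do not contribute to the trace of $DX$ on this plane. The trace on $z^\perp$ is $-k\langle z,W_1\rangle$. Therefore
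\[
\Div X=-k\,\langle z,W_1\rangle+O(eP)\,,
\]
and \eqref{e:FV} gives $|[\langle z,W_1\rangle]|\le C(\|\phi\|+E)$.
\end{proof}

\subsection{The proof of Theorem \ref{t:axis}}

\begin{proof}[Proof of Theorem \ref{t:axis}]
Take $[s_1,s_2]\subset[a,b]$ of length $\ell\in(0,1]$ and write $\sigma=\sigma(s_1,s_2)$. We will find a time $s_*\in[s_1,s_2]$ such that, for every $r\in[s_1,s_2]$,
\begin{equation}\label{e:local}
C^{-1}\Big|\int_r^{s_*}\cT'\,ds\Big|-C\sigma\le\dist\big(\ax(\mu_r),\ax(\mu_{s_*})\big)\le C\,\Big|\int_r^{s_*}\cT'\,ds\Big|+C\sigma\,.
\end{equation}
Since $\sigma$ is additive, \eqref{e:axis} follows by taking $r=s_1,s_2$, summing over a partition of $[a,b]$, and taking the supremum over partitions.

The manifold $\cC_k$ has finite diameter and $\int_{s_1}^{s_2}|\cT|\le C\sqrt\sigma$. So we may assume that $\sigma$ is less than a small fixed constant. Put $\gamma=\sqrt{\ell\sigma}+\sigma$, so that $\gamma^2\le4\sigma$. By \eqref{e:energy}, we can choose $s_*$ so that $\mu_{s_*}$ is a surface with
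\begin{equation}\label{e:good}
\|\phi\|^2\le2\sigma/\ell\,.
\end{equation}

\vskip2mm\noindent
{\bf Step 1: The change in the moments.} Rotate so that \eqref{e:normal} holds for $\mu_r$, and keep this $Q$ fixed. By \eqref{e:slow}, all $\mu_s$ with $s\in[s_1,s_2]$ are close enough to $\theta\Sigma$ for Theorem \ref{t:static} and \eqref{e:DM} to apply. Using \eqref{e:move} for the bounded functions $\Psi_{v,Q}$, we get
\begin{equation}\label{e:mbound}
|m(\mu_s,Q)|\le C\gamma\,.
\end{equation}
Theorem \ref{t:static} then gives
\begin{equation}\label{e:Ebound}
E(\mu_s,Q)\le C(\|\phi\|+\gamma)
\end{equation}
at $s_*$ and at almost every $s$. Thus $\int_{s_1}^{s_2}E\,\|V\|\,ds\le C\sigma$ by \eqref{e:energy}.

Now apply \eqref{e:move} again, this time to $\Psi_{J,Q}$ with $J\in\fm$. Since $V$ is normal, \eqref{e:grad} and \eqref{e:torque} improve \eqref{e:mbound} to
\begin{equation}\label{e:mrot}
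m^\rot(\mu_{s_*},Q)=\int_r^{s_*}\cT_\fm\,ds+O(\sigma)\,,
\end{equation}
where $\cT_\fm$ is the projection of $\cT$ onto $\fm$.

\vskip2mm\noindent
{\bf Step 2: The change in the axis.} Let $(J,Q+Q')$ be the zero of $\mathsf M=\mathsf M_{\mu_{s_*}}$. The distance in \eqref{e:local} is $|J|$. By \eqref{e:DM} and \eqref{e:mbound}, we have $|J|+|Q'|\le C\gamma$. Expanding the $\fm$-component of $\mathsf M$ about $(0,Q)$ gives
\[
0=m^\rot(\mu_{s_*},Q)+(\partial_J\mathsf M^\rot)\,J+(\partial_Qm^\rot)\,Q'+O(\gamma^2)\,.
\]
By \eqref{e:cross}, \eqref{e:good} and \eqref{e:Ebound}, the third term is bounded by
\[
C\min\big\{1,\sqrt{\sigma/\ell}+\gamma\big\}\,\big(\sqrt{\ell\sigma}+\sigma\big)\le C\sigma\,.
\]
Together with \eqref{e:mrot}, this shows that
\[
-(\partial_J\mathsf M^\rot)\,J=\int_r^{s_*}\cT_\fm\,ds+O(\sigma)\,.
\]
The operator on the left and its inverse are bounded by \eqref{e:DM}.

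It remains to replace $\cT_\fm$ by $\cT'$. The bound $|J|\le C\gamma$ holds for every choice of $r$, so $\ax(\mu_s)$ oscillates by at most $C\gamma$ on $[s_1,s_2]$. Hence $\int|\cT_\fm-\cT'|\le C\gamma\int\|g\|\le C\sigma$. This proves \eqref{e:local}.
\end{proof}

\section{Uniqueness of tangent flows}

We can now prove the main theorem and its corollary.

\begin{proof}[Proof of Theorem \ref{t:main}]
The function $F(\mu_s)-\int_0^s\|g\|^2$ is nonincreasing by \eqref{e:energy} and bounded by \eqref{e:L2}. So $F(\mu_s)$ converges, necessarily to $F(\theta\Sigma)$, and $\sigma(s,\infty)\to0$. By \eqref{e:slow}, $\dist(\mu_s,\mu_{s+r})\to0$ uniformly for bounded $r$. The set $\Omega\subset\cM$ of limit points of $\mu_s$ is therefore compact and connected.

By \eqref{e:energy} and \eqref{e:slow}, each $\mu\in\Omega$ is a limit of surfaces $\mu_{s_j}$ with $\|\phi_j\|\to0$. Varifold compactness and \eqref{e:FV} show that $\mu$ is a surface with $\phi=0$.

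Suppose that $\mu\in\Omega\cap\cU$, and rotate so that \eqref{e:normal} holds. Theorem \ref{t:static} gives $Q=0$ and $E=0$, so $\mu$ is supported on $\Sigma$. Applying \eqref{e:FV} to tangential fields shows that the multiplicity is constant. It equals $\theta$ because $F(\mu)=F(\theta\Sigma)$. Thus $\Omega\cap\cU=\Omega\cap\theta\,\cC_k$, and this set is nonempty, open and closed in $\Omega$. We conclude that $\Omega\subset\theta\,\cC_k$, which is the first assertion.

It follows that $\mu_s\in\cU$ for all large $s$. If \eqref{e:L1} holds, then $\ax(\mu_s)$ has finite total variation by Theorem \ref{t:axis}, so it converges to some $\Sigma_\infty\in\cC_k$. If $\theta\Sigma'\in\Omega$, then continuity of $\ax$ gives $\Sigma'=\ax(\theta\Sigma')=\Sigma_\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
(1) The first claim follows from $|\cT|\le C\|g\|$. H\"older's inequality and the area bound give
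\[
\|g\|\le C\,(-t)^{\frac12(1-\frac np)}\,\|G\|_{L^p(M_t)}\,.
\]
Since $ds=dt/(-t)$, H\"older's inequality in time shows that $\|g\|\in L^1\cap L^2$ when $\frac np+\frac2q<1$.

(2) Here $\int\|g\|^2\,ds\le C\int\lambda^2\,dt$. The product of $Jx$ with any radial function is divergence free, so $\cT\equiv0$.

(3) The outward normal speed is $v=\lambda-H$, where $\lambda(t)$ is the average of $H$. To apply (2), we need $\lambda\in L^2$ and the area bound. The first is well known (cf.\ \cite{MSS}), and we recall the argument. The enclosed volume $V_0$ is constant and $\frac{d}{dt}|M_t|=-\int v^2$. The divergence theorem gives
\[
(n+1)\,V_0\,\lambda=\int_{M_t}(H+v)\,\langle x,\nn\rangle=n\,|M_t|+\int_{M_t}v\,\langle x,\nn\rangle\,.
\]
With $R=\max_{M_t}|x|$, we obtain $R'\le|\lambda|\le C(1+R\,\|v\|_{L^2(M_t)})$. Since $\|v\|_{L^2(M_t)}\in L^2(-1,0)$, Gronwall's inequality bounds $R$, and then $\lambda\in L^2$.

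For the area bound, take $t_0\ge0$ and set $F_{t_0}(t)=(t_0-t)^{-n/2}\int_{M_t}\e^{-|x|^2/4(t_0-t)}$. The monotonicity computation gives $F_{t_0}'\le\frac14\lambda^2F_{t_0}$. So $F_{t_0}$ is bounded independently of $t_0$, and we choose $t_0=t+r^2$.
\end{proof}

\section{Flows with more than one blowup}

This section proves Theorem \ref{t:examples}. It is enough to construct $\mu_s$ for large $s$ and then translate in $s$.

\subsection{Turning the axis with a force}

Any smooth family of hypersurfaces with normal velocity $V$ is a rescaled flow with forcing $g=V-\phi$, and its torque is given by \eqref{e:torque}. Let $Jx=y_1\partial_{z_1}-z_1\partial_{y_1}$. The families below are invariant under reflection in every coordinate other than $z_1$ and $y_1$. Their torque is therefore a multiple of $J$.

\begin{proof}[Proof of Theorem \ref{t:examples}(1) and (3)]
For (1), take $\mu_s=\e^{(\log s)J}\,\Sigma$. Both $\|g\|$ and $|\cT|$ are constant multiples of $1/s$, and every $\e^{\alpha J}\Sigma$ is a limit point. For (3), take $\mu_s=\e^{(\log s)J}\,\Sigma+\e^{-(\log s)J}\,\Sigma$. The two torques cancel, and $2\Sigma$ is one of the limit points.
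\end{proof}

In (2), the surface turns by changing its shape cyclically, like a swimmer in a viscous fluid \cite{SW}.

\begin{proof}[Proof of Theorem \ref{t:examples}(2)]
Choose $0\ne a\in C_c^\infty(\RR^{n-k})$ that is odd in $y_1$ and even in the other variables, and put $b=\partial_1a$. For small $\lambda\in\RR^2$, let $\Gamma_\lambda$ be the hypersurface $|z|=r$, where
\[
r=\sqrt{2k}+\lambda_1\,a(y)+\lambda_2\,\nu_1\,b(y)\,.
\]
Pairing the normal velocity of this family with $Jx$ defines a one-form $\beta=\beta_1\,d\lambda_1+\beta_2\,d\lambda_2$. Explicitly,
\[
\beta_i=\int_{\Sph^k\times\RR^{n-k}}\frac{\partial r}{\partial\lambda_i}\,\Big(y_1\nu_1-\frac{y_1}{r}\langle\nabla_\nu r,\nabla_\nu\nu_1\rangle+r\,\nu_1\,\partial_1r\Big)\,\frac{r^k}{W}\,\e^{-\frac{r^2+|y|^2}{4}}\,d\nu\,dy\,,
\]
where $W^2=1+r^{-2}|\nabla_\nu r|^2+|\nabla_yr|^2$.

By parity, $\beta=0$ at $\lambda=0$. The factor $r^k\e^{-r^2/4}/W$ is constant up to $O(|\lambda|^2)$. The averages of $\nu_1^2$ and $|\nabla_\nu\nu_1|^2$ over the unit sphere are $\frac1{k+1}$ and $\frac k{k+1}$. So, for some $c>0$, we have at $\lambda=0$
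\[
\frac{\partial\beta_2}{\partial\lambda_1}=c\int b^2\,\e^{-\frac{|y|^2}4}\,,\qquad
\frac{\partial\beta_1}{\partial\lambda_2}=c\int a\,\Big(\partial_1b-\frac{y_1}2\,b\Big)\,\e^{-\frac{|y|^2}4}=-c\int b^2\,\e^{-\frac{|y|^2}4}\,.
\]
Let $I(\lambda)>0$ be the value of $\|(Jx)^\perp\|^2$ on $\Gamma_\lambda$. It follows that
\begin{equation}\label{e:holonomy}
\beta/I=c_1\,(\lambda_1\,d\lambda_2-\lambda_2\,d\lambda_1)+dq+O(|\lambda|^2)\,,
\end{equation}
where $c_1>0$ and $q$ is a quadratic form.

Set $\mu_s=\e^{\alpha(s)J}\,\Gamma_{\lambda(s)}$ with $\alpha'=-\beta(\lambda')/I$. Then $\cT\equiv0$ and $\|g\|\le C(|\lambda|+|\lambda'|)$. For $\lambda(s)=s^{-1/2}(\cos s,\sin s)$, we get $\|g\|\le Cs^{-1/2}$. By \eqref{e:holonomy}, $\alpha'\to0$ and $\alpha=-c_1\log s+O(1)$. Hence every $\e^{\alpha J}\Sigma$ generates a tangent flow.
\end{proof}

\begin{Rem}\label{r:power}
Let $\lambda$ instead run once, in unit time, around a circle of radius $\epsilon$, starting and ending at $0$. The flow starts and ends at cylinders, $\cT\equiv0$, and $\sigma\le C\epsilon^2$. By \eqref{e:holonomy}, the angle between the two cylinders is $2\pi c_1\epsilon^2+O(\epsilon^3)$. So $\sigma$ cannot be replaced by $o(\sigma)$ in the upper bound in \eqref{e:axis}.
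\end{Rem}

\subsection{An unforced flow}

We will build a shrinking network of curves in $\RR^3$. We prescribe a slow motion of its vertices, solve for the arcs between them, and then choose the multiplicities so that the forces at the vertices balance.

\begin{proof}[Proof of Theorem \ref{t:examples}(4)]
It suffices to treat $n=1$ and take the product with $\RR^{n-1}$. For a curve in the sphere $\{|x|=\sqrt2\}$, the field $\phi$ is the geodesic curvature vector. Consider curves of the form
\[
\varphi\mapsto\sqrt2\,(1+f^2)^{-1/2}\,(\cos\varphi,\sin\varphi,f)\,,\qquad f=f(\varphi,s)\,.
\]
With primes denoting $\varphi$-derivatives, the rescaled MCF is
\begin{equation}\label{e:csf}
\partial_sf=a(f,f')\,(f''+f)\,,\qquad a(f,f')=\frac{(1+f^2)^2}{2\,(1+f^2+f'^2)}\,.
\end{equation}
The graphs $f=c\cos(\varphi-\varphi_0)$ are great circles. Put
\[
c(s)=\sin^2(\log s)+s^{-1/4}\,,
\]
so that $c\ge s^{-1/4}$ and $\partial_s^jc=O(s^{-j})$.

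\vskip2mm\noindent
{\bf Step 1: The arcs.} Let $\mathcal I$ be either $[-\frac\pi3,\frac\pi3]$ or $[\frac\pi3,\frac{2\pi}3]$. We claim that, for large $s$, \eqref{e:csf} has a smooth solution $f=c(s)\cos\varphi+u$ on $\mathcal I$ with $u=0$ on $\partial\mathcal I$ and
\begin{equation}\label{e:udecay}
\|u\|_{C^2(\mathcal I)}=O(s^{-1})\,,\qquad\|\partial_su\|_{C^2(\mathcal I)}=O(s^{-2})\,.
\end{equation}

Let $\mathcal P=\partial_s-a_0\,(\partial_\varphi^2+1)$, where $a_0=a(c\cos\varphi,-c\sin\varphi)$ lies between two positive constants. Let $\varphi_0$ be the midpoint of $\mathcal I$ and let $j\in\{1,2\}$. The function $b=s^{-j}\cos\frac54(\varphi-\varphi_0)$ is comparable to $s^{-j}$ on $\mathcal I$. For $s\ge s_0$, with $s_0$ large, it satisfies
\[
\mathcal Pb=\Big(\frac9{16}\,a_0-\frac js\Big)\,b\ge C^{-1}s^{-j}\,.
\]
Suppose that $v$ vanishes on $\partial\mathcal I$ and near $s=s_0$. The maximum principle and the parabolic Schauder estimates give
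\begin{equation}\label{e:schauder}
\sup_s\,s^j\,\|v\|_{C^{2,\alpha}(\mathcal I\times[s,s+1])}\le C\,\sup_s\,s^j\,\|\mathcal Pv\|_{C^{\alpha}(\mathcal I\times[s,s+1])}\,.
\end{equation}
This holds on any time interval that starts at $s_0$, and $C$ does not depend on $s_0$.

Let $\chi(s)$ be a cutoff that vanishes near $s_0$ and equals one for $s\ge s_0+1$. We solve
\[
\mathcal Pu=\big(a(f,f')-a_0\big)\,(u''+u)-\chi\,(\partial_sc)\cos\varphi
\]
with zero initial and boundary values. On a fixed ball for the norm in \eqref{e:schauder} with $j=1$, the first term on the right has Lipschitz constant $O(1/s_0)$. So the contraction mapping principle gives a solution when $s_0$ is large. It is smooth by Schauder theory.

Differentiating in $s$, we find that $\mathcal P(\partial_su)$ is a sum of two terms. One is linear in $\partial_su$ and its first two $\varphi$-derivatives, with coefficients $O(1/s)$ in $C^\alpha$. The other is $O(s^{-2})$ in $C^\alpha$. Applying \eqref{e:schauder} with $j=2$ on finite time intervals, and absorbing the first term, proves \eqref{e:udecay}.

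By uniqueness of the fixed point, $f$ is even on the first interval and odd about $\frac\pi2$ on the second. Extend it by $f(\varphi+\pi)=-f(\varphi)$. The result is even in $\varphi$, and its graph is a closed curve made of two long arcs and two short arcs.

\vskip2mm\noindent
{\bf Step 2: The multiplicities.} Let $\mu_s$ be the union of this curve and its rotations by $\pm\frac{2\pi}3$ about the vertical axis. Give the long arcs multiplicity $\vartheta_1(s)$ and the short arcs multiplicity $\vartheta_2(s)$. There are six vertices, and they are all equivalent under these rotations and $x\mapsto-x$.

At the vertex $\varphi=\frac\pi3$, $f=\frac c2$, the original curve crosses its rotation by $\frac{2\pi}3$. Since $f$ is even, the rotated curve is the mirror image of the original in the meridian through this vertex. Hence the components of the four weighted conormals perpendicular to the meridian cancel. The components along the meridian cancel exactly when
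\begin{equation}\label{e:snell}
\vartheta_1\,\beta_-=\vartheta_2\,\beta_+\,,\qquad\text{where }\ \beta_\pm=\frac{f'}{\sqrt{1+f^2+f'^2}}\,\Big(\frac\pi3\pm0\Big)\,.
\end{equation}
Write $f'(\frac\pi3\pm0)=-\frac{\sqrt3}2\,c\,(1+\epsilon_\pm)$. By \eqref{e:udecay} and $c\ge s^{-1/4}$, we have $\epsilon_\pm=O(s^{-3/4})$ and $\partial_s\epsilon_\pm=O(s^{-3/2})$. Now $\varrho=\log(\beta_-/\beta_+)$ is a function of $(c,\epsilon_-,\epsilon_+)$ that is smooth up to $c=0$ and vanishes when $\epsilon_\pm=0$. Thus $\varrho\to0$ and $\partial_s\varrho=O(s^{-3/2})$. We can therefore define
\[
\vartheta_1(s)=\exp\int_s^\infty|\partial_s\varrho|\,,\qquad\vartheta_2=\e^{\varrho}\,\vartheta_1\,.
\]
These satisfy \eqref{e:snell}, are nonincreasing, and tend to one. In particular, they lie in $[1,1+\epsilon]$ for large $s$.

\vskip2mm\noindent
{\bf Step 3: The flow and its blowups.} Let $M_t=\sqrt{-t}\,\mu_s$. Each arc of $M_t$ moves by its curvature. By \eqref{e:snell}, the boundary terms at the vertices cancel, both in the first variation and in the transport formula for $\int\psi\,dM_t$. The change in the multiplicities contributes a nonpositive term to that formula. Hence \eqref{e:brakke} holds with $G=0$, and the area bound is clear.

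The limit points of $c(s)$ fill $[0,1]$. So the limit points of $\mu_s$ are the sums of the three great circles $f=c\cos(\varphi-\frac{2\pi i}3)$, $i=0,1,2$, for all $c\in[0,1]$. When $c=0$, this is the equator with multiplicity three.
\end{proof}

\appendix

\section{Geometric quantities near a surface of revolution}\label{s:app}

\begin{proof}[Proof of Lemma \ref{l:model}]
The substitution $y=|Q|^{-1/3}\hat y$ shows that $|\nabla^ju_Q|\le C_j\,|Q|^{1/3}$ for all $j\ge0$ and $|Q|\le1$. Directly from the definition, every derivative of $u_Q$ in $(y,Q)$ is bounded by some $P$. Also, $u_Q-p_Q$ and its first two $y$-derivatives are $O(|Q|^3P)$. Put $r=\sqrt{2k}+u_Q$.

(1) If $d(x)<1$ and $Q$ is small, then $|z|>\frac13$. A nearest point has the form $(r(y')\,\nu,y',0)$, where $y'$ minimizes $(|z|-r(y'))^2+|y-y'|^2$. This function of $y'$ is uniformly convex. So the minimizer is unique and is determined by
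\begin{equation}\label{e:foot}
y'-y=\big(|z|-r(y')\big)\,\nabla u_Q(y')\,.
\end{equation}
The claims follow from the implicit function theorem.

(2) Let $A$ be the second fundamental form of $\Sigma_Q$ at $\pi(x)$. View $A^\xi=\langle A,\xi\rangle$ as a symmetric operator that vanishes on the normal space. For small $Q$, its eigenvalues are at most $\frac45d$ in absolute value. Differentiating $x=\pi+\xi$ and taking tangential parts gives $(1-A^\xi)\,D\pi=1-\bN$. Hence $D\xi$ is symmetric and
\[
D\xi=\bN-A^\xi+O(d^2)\,.
\]

(3) Let $\phi_Q$ denote the field $\phi$ of $\Sigma_Q$, evaluated at $\pi(x)$. We have $\Tr(\Pi\bN)=e^2$, $\Tr(\Pi A^\xi)=\Tr A^\xi+O(de)$ and $\langle x,\xi\rangle=\langle\pi,\xi\rangle+d^2$. Therefore
\[
\Div\xi=e^2-\langle\phi_Q,\xi\rangle+O(de+d^2)\,.
\]
For a surface of revolution,
\[
\sqrt{1+|\nabla r|^2}\;|\phi_Q|=\Big|\,\Delta r-\frac{\nabla^2r\,(\nabla r,\nabla r)}{1+|\nabla r|^2}-\frac kr+\frac{r-\langle y,\nabla r\rangle}2\,\Big|\,.
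\]
The expression inside the absolute value vanishes at $r=\sqrt{2k}$. Its linearization there is $\cL+1$, which annihilates $p_Q$. Thus $|\phi_Q|\le|Q|^2P$.

(4) We have $|\bN\,\Pi_y|=|\nabla u_Q|\,(1+|\nabla u_Q|^2)^{-1/2}$, evaluated at $y'$. By \eqref{e:foot}, $|y'-y|\le|Q|\,P$. The claim follows since $\nabla p_Q=2Qy$.
\end{proof}

\end{document}
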